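\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\Aut}{\operatorname{Aut}}

\begin{document}
\title{On $\mu$-Zariski tuples with isotopic links}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We ask how many connected components of the $\mu$-constant stratum can share one embedded topological type. For plane curves the answer is one. For every number $n\ge 3$ of variables, we construct $\exp(c\,\mu^{1-1/n}\log\mu)$ isolated hypersurface singularities of one topological type which lie in pairwise different components (Theorem \ref{main}). They have the same tangent cone and the same $\mu^*$-sequence, they are ambient bi-Lipschitz equivalent, and their links are carried to one another by contact isotopies of the sphere. For comparison, the whole stratum has at most $\exp(n\mu\log\mu)$ components. The tangent cone is a Kummer cover with a large set of nodes. Symplectic isotopies permute these nodes arbitrarily, while algebraic deformations realize very few permutations.
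\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $f$ be an analytic function germ on $(\C^n,0)$ with an isolated critical point, and let $V(f)$ be its zero set. The link $K_f=V(f)\cap S^{2n-1}_r$, $r\ll1$, is a contact submanifold of the standard sphere. Two germs are {\em $\mu$-equivalent} if they lie in one connected component of the $\mu$-constant stratum. Such germs have the same embedded topological type. This is the theorem of L\^e and Ramanujam \cite{LR} for $n\ne3$, and the case $n=3$ is treated in the recent preprint \cite{OA1}. For $n=2$ the converse is classical. This paper is about the converse for $n\ge3$.

Oka \cite{Oka} calls two germs a {\em $\mu$-Zariski pair} if they have the same monodromy zeta function but are not $\mu$-equivalent. His examples come from pairs of plane quartics, and their links are not homeomorphic. For surfaces built on a Zariski pair of curves he shows that the links are diffeomorphic, and he leaves open whether the diffeomorphism extends to $S^5$. It cannot when the Jordan forms of the monodromies differ, as in Artal Bartolo's example \cite{Artal}. Further pairs, in the $\mu$-constant stratum or in parts of it, appear in \cite{EO,EIO,EIOT}. In each of these constructions the two germs are separated by a difference between two projective curves.

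We know of two earlier sources of topologically equivalent objects in different components. One is complex conjugation; see \cite{RS} for projective curves. The other is the recently announced failure of Zariski's multiplicity conjecture \cite{OA2}. There the multiplicities differ, so the links are not contact isotopic, by McLean \cite{McLean}.

We show that the converse of the L\^e--Ramanujam theorem fails on a very large scale, even after the tangent cone, the Lipschitz geometry and the contact geometry have been fixed. For each $n\ge3$ and each large $M$ we construct
\[
\exp\bigl(c\,M^{1-1/n}\log M\bigr)
\]
germs with Milnor number at most $M$ which agree in all these respects and are pairwise not $\mu$-equivalent (Theorem \ref{main}). Here $c>0$ depends only on $n$. In particular, any two of them form a $\mu$-Zariski pair for which the diffeomorphism of the links does extend to the sphere. The exponent $1-1/n$ cannot be replaced by a number larger than $1$ (Proposition \ref{upper}). We do not determine the exact order of growth, and we do not decide Oka's question for an arbitrary Zariski pair of curves.

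All our germs have one initial form. They differ in the orders at which the higher terms smooth the nodes of the tangent cone, and we pass from one germ to another by permuting these orders. The germs are defined in \S3. In \S4 we prove that $\mu$-constant paths realize few permutations. In \S5 we realize all of them by isotopies.

Several ingredients are borrowed. Exchanging orders between branches of a singular locus was used by Schrauwen, Steenbrink and Stevens \cite{SSS} to obtain plane curves with equal spectral pairs. Kummer covers are a familiar source of Zariski pairs \cite{Oka2,ACO}. Controlling the tangent cone by the first factor of the zeta function and the non-splitting theorem is Oka's method \cite{Oka}. For $\mu^*$-constant families of surfaces with nodal tangent cone and a single common order, the constancy of the order is proved in \cite{EO2}. Our theorem may also be seen as a local counterpart of Manetti's examples of diffeomorphic surfaces which are not deformation equivalent \cite{Manetti}.

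\section{Preliminary}
Throughout, $n\ge3$. We write $\mathcal O$ for the local ring of $(\C^n,0)$ and $\mathfrak m$ for its maximal ideal. For a form $P$, the symbol $V(P)$ denotes the hypersurface in $\PP^{n-1}$. A {\em node} is a singularity of type $A_1$.

\subsection{The $\mu$-constant stratum}
A germ with Milnor number $\mu$ is determined, up to a change of coordinates, by its $(\mu+1)$-jet. So we define the stratum $\mathcal M_\mu$ as the set of jets in $\mathfrak m^2/\mathfrak m^{\mu+2}$ with Milnor number $\mu$. It is Zariski locally closed, and its connected components are path connected. The following bound is included only for comparison.

\begin{Proposition}\label{upper}
For $\mu\ge2$, the stratum $\mathcal M_\mu$ has at most $\mu^{n\mu}$ irreducible components.
\end{Proposition}
\begin{proof}
Let $J_f$ be the Jacobian ideal. By Nakayama's lemma, $\mu(f)\ge\mu$ if and only if $\dim\mathcal O/(J_f+\mathfrak m^\mu)\ge\mu$. This is a rank condition on a matrix with at most $\mu^n$ rows, whose entries are linear in $f$. It defines a closed set by equations of degree at most $\mu^n$, and $\mathcal M_\mu$ is open in this set. By B\'ezout's theorem there are at most $\mu^{nj}$ irreducible components of codimension $j$. Every component of $\mathcal M_\mu$ contains an orbit of the group of coordinate changes, so its codimension is at most $\dim\mathfrak m^2/\mathfrak mJ_f=\mu-1$. Now sum over $j<\mu$.
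\end{proof}

\subsection{Equisingular deformations}\label{es}
Suppose that $V(P)$ has degree $d$ and isolated singularities. Its Euler characteristic differs from that of a smooth hypersurface of degree $d$ by the total Milnor number, with a sign depending only on $n$. Let $P'$ be near $P$, with $\chi(V(P'))=\chi(V(P))$. By semicontinuity and the non-splitting theorem \cite{Lazzeri,Le}, near each singular point of $V(P)$ there is exactly one singular point of $V(P')$, and it has the same Milnor number.

If the singularities of $V(P)$ are simple, their analytic types are preserved as well. The set of such $P'$ is then the zero fiber of the map to the product of the semiuniversal deformation spaces of the singular points. Let $I_j(P)$ be the space of forms of degree $j$ which belong to the Tjurina ideal of $V(P)$ at every singular point. The Zariski tangent space of this zero fiber at $P$ is $I_d(P)$.

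We shall use the following facts for a hypersurface $V(F)\subset\PP^{n-1}$ of degree $\delta\ge3$ whose singularities are nodes. Put $\theta=(n-1)(\delta-2)/2$.
\begin{enumerate}
\item[(N1)] Every relation among the partial derivatives of $F$ with coefficients of degree less than $\theta$ is a Koszul relation (Dimca--Saito \cite{DS}).
\item[(N2)] The nodes impose independent conditions on forms of degree greater than $\theta-1$. This is equivalent to (N1) by the duality of \cite{Dimca}.
\end{enumerate}

\subsection{The Milnor number and the blowing-up}
Let $Y\to\C^n$ be the blowing-up of the origin, with exceptional divisor $E=\PP^{n-1}$. In a standard chart we write $x=(zu_1,\dots,zu_{n-1},z)$. If $f$ has multiplicity $d$ and initial form $P$, its pull-back is $z^d\tilde f(u,z)$. The strict transform $\widetilde V=\{\tilde f=0\}$ meets $E$ in $V(P)$.

Assume that $f$ and $V(P)$ have isolated singularities. For $p\in\Sing V(P)$ put
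\[
\nu_p(f)=\mu(\widetilde V,p)+\mu(V(P),p).
\]
If $p$ is a node and $g=\tilde f|_E$, the Morse lemma with a parameter gives
\begin{equation}\label{morse}
\tilde f(u,z)=g(\varphi(u,z))+c(z),\qquad \varphi(u,0)=u,
\end{equation}
near $p$. In this case $\nu_p(f)=\operatorname{ord}c$. The next formula is known (see \cite{Melle} for surfaces). We recall the proof.

\begin{Lemma}\label{milnor}
$\mu(f)=(d-1)^n+\sum_{p}\nu_p(f)$.
\end{Lemma}
\begin{proof}
Teissier's lemma \cite{Teissier} says that the polar curve of a function with respect to a coordinate meets the zero set of the function with multiplicity $\mu+\mu'$. Here $\mu'$ is the Milnor number of the section by the coordinate hyperplane.

Choose $\{x_n=0\}$ transversal to $V(P)$, and let $\Lambda=\{\partial_1f=\dots=\partial_{n-1}f=0\}$. Then
\[
\Lambda\cdot\{x_n=0\}=(d-1)^{n-1},\qquad \Lambda\cdot V(f)=\mu(f)+(d-1)^{n-1}.
\]
The strict transform of $\Lambda$ lies in the chart above. It is the polar curve $\{\partial_u\tilde f=0\}$, since the latter meets $E$ in a finite set. Teissier's lemma for $\tilde f$ now gives $\Lambda\cdot V(f)=d(d-1)^{n-1}+\sum_p\nu_p(f)$.
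\end{proof}

\subsection{The tangent cone along a $\mu$-constant path}
We call a form {\em stable} if it is stable in the sense of geometric invariant theory. The group $\GL_n$ acts properly on the set of stable forms, with finite stabilizers \cite{GIT}.

\begin{Lemma}\label{path}
Let $f_t$, $0\le t\le1$, be a path in $\mathcal M_\mu$, and let $P_t$ be the initial form of $f_t$. Assume that $P_0$ has degree $d>2n+2$ and that $V(P_0)$ has only simple singularities. Then every $P_t$ is a stable form of degree $d$, and $\chi(V(P_t))$ is constant.
\end{Lemma}
\begin{proof}
The multiplicity is constant in a $\mu$-constant family, by Fern\'andez de Bobadilla and Pe\l ka \cite{BP}. The spectrum, which we place in $(0,n)$, is also constant \cite{Varchenko,Steenbrink}. Hence so is the Lefschetz number of the $d$-th power of the monodromy. By A'Campo's formula \cite{ACampo}, this number is $d\,\chi(\PP^{n-1}\setminus V(P_t))$.

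For $0<c<1$, the colength of the multiplier ideal $\mathcal J(f_t^c)$ is the number of spectral numbers which are at most $c$ (see \cite{Budur}). So it does not depend on $t$. Put $c_0=(n+1)/d<1/2$. The colength is at most one if and only if all linear forms belong to $\mathcal J(f_t^c)$. On $Y$, this means that $|z|^{-2(cd-n)}|\tilde f_t|^{-2c}$ is locally integrable along $E$. It holds for all $c<c_0$ if and only if $(Y,E+c_0\widetilde V_t)$ is log canonical along $E$. By adjunction and its inversion \cite{EMY}, this is equivalent to the log canonicity of $(E,c_0\operatorname{div}P_t)$.

A simple singularity has log canonical threshold greater than $1/2$. So the condition holds for $t=0$, and hence for all $t$. Thus the threshold of $\operatorname{div}P_t$ is greater than $n/d$.

This implies stability, as in \cite{Hacking}. Indeed, if $P_t$ is not stable, there are coordinates and integer weights $w_1\ge\dots\ge w_n$, with $\sum w_i=0$ and $w_n<0$, such that all monomials of $P_t$ have weight at least $0$. In the chart $x_n=1$ use the weights $w_i-w_n\ge0$. Their sum is $-nw_n$, and all monomials of $P_t$ have weight at least $-dw_n$. So the threshold is at most $n/d$.
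\end{proof}

\section{$\mu$-Zariski tuples}
\subsection{The base hypersurfaces}
For each $n$ we fix a hypersurface $\Gamma\subset\PP^{n-1}$, and we denote its degree by $\delta$.
\begin{enumerate}
\item[(a)] For $n=3$, $\Gamma$ is the sextic
\[
y_1y_2y_3\bigl((y_1+y_2+y_3)^3-27y_1y_2y_3\bigr)=0.
\]
It is a nodal cubic together with its three flex tangents. Its singularities are $3A_5+4A_1$. The nodes are $(1:1:1)$ and the three coordinate points.
\item[(b)] For $n=4$, $\Gamma$ is a Kummer quartic, with $16$ nodes.
\item[(c)] For $n\ge5$, put $r=2$ if $n=5,6$, and $r=3$ if $n\ge7$. Then $\Gamma$ is the cubic
\[
(n-2r)^2\sum y_i^3-\Bigl(\sum y_i\Bigr)^3=0.
\]
\end{enumerate}
In (c), the singular points are the $\binom nr$ points with $r$ coordinates equal to $-1$ and the others equal to $1$. They are nodes, because the Hessian matrix there is an invertible diagonal matrix minus a matrix of rank one. In the basis $e_i'=\frac1r(1,\dots,1)-2e_i$, they are the sums of $r$ distinct basis vectors.

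Consider the set of forms of degree $\delta$ whose hypersurfaces have the same singularities as $\Gamma$. Let $\mathcal E$ be its connected component which contains the equation of $\Gamma$. It is constructible and $\GL_n$-invariant.

\begin{Lemma}\label{base}
For every $F\in\mathcal E$, the space $I_{\delta-1}(F)$ is spanned by the partial derivatives of $F$, and $I_j(F)=0$ for $j\le\delta-2$.
\end{Lemma}
\begin{proof}
The partial derivatives lie in $I_{\delta-1}(F)$. They are linearly independent, as $V(F)$ is not a cone.

For $n=3$, a sextic with simple singularities and total Milnor number $19$ is a free curve \cite{DP}. This means that its Jacobian ideal is saturated, which gives the first assertion.

For $n=4,5,6$, the nodes impose independent conditions in degree $\delta-1$, by (N2). So $\dim I_{\delta-1}(F)$ equals $20-16$, $15-10$ and $21-15$ respectively. In each case this is $n$.

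Let $n\ge7$, and first let $F$ be the equation of $\Gamma$. We use the basis $e_i'$. The square-free cubic monomials separate the nodes, so
\[
\dim I_3(F)=\binom{n+2}3-\binom n3=n^2.
\]
By (N1), every $\GL_n$-orbit in $\mathcal E$ has dimension $n^2$. Hence the orbit of $F$ is closed in $\mathcal E$, and by \S\ref{es} it is open. So it equals $\mathcal E$, and it suffices to treat this $F$. For $n\ge5$, the equations $c_{ij}+c_{jk}+c_{ik}=0$, taken over all triples of distinct indices, force $c_{ij}=0$. Thus no nonzero combination of square-free quadratic monomials vanishes at all the nodes, and $\dim I_2(F)\le n$.

Finally, suppose that $0\ne H\in I_{\delta-2}(F)$. Then the forms $y_iH$ span $I_{\delta-1}(F)$. So $H$ divides all partial derivatives of $F$, which is impossible for isolated singularities. The vanishing in lower degrees follows by multiplication.
\end{proof}

\subsection{Admissible forms and Kummer covers}
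We say that a form $F(X_1,\dots,X_n)\in\mathcal E$ is {\em admissible} if it satisfies the following conditions.
\begin{enumerate}
\item[(A1)] For each $i$, the section $V(F)\cap\{X_i=0\}$ has exactly one singular point $o_i$. This point is a node of the section and a node of $V(F)$.
\item[(A2)] The sections by all smaller coordinate subspaces are smooth. For a coordinate point, this means that it is not on $V(F)$.
\end{enumerate}
Let $\mathcal A$ be the set of admissible forms. It is constructible, and invariant under permutations and rescalings of the coordinates. By (A2), only the $i$-th coordinate of $o_i$ vanishes. The other singular points of $V(F)$ lie in the torus $T=\{X_1\cdots X_n\ne0\}$.

Choose $n$ distinct nodes of $\Gamma$, and a general hyperplane through each of them. By Bertini's theorem, the equation of $\Gamma$ is admissible in the coordinates given by these hyperplanes. As $\Gamma$ has more than $n$ nodes, every admissible form has a node in $T$.

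Fix an integer $q\ge3$, and put
\[
\kappa(x_1,\dots,x_n)=(x_1^q,\dots,x_n^q),\qquad d=\delta q.
\]
Let $G\subset\GL_n$ be the group of diagonal matrices whose entries are $q$-th roots of unity. The $G$-invariant forms of degree $d$ are the forms $\kappa^*F$ with $\deg F=\delta$.

Take $F\in\mathcal A$, and put $P=\kappa^*F$ and $C=V(P)$. In an affine chart at $o_i$ there are local coordinates $(X_i,Z_1,\dots,Z_{n-2})$ such that
\begin{equation}\label{anchor}
F=Z_1^2+\dots+Z_{n-2}^2+c(X_i),\qquad \operatorname{ord}c=2.
\end{equation}
So $C$ has $q^{n-2}$ points of type $A_{2q-1}$ over $o_i$. Over each singular point of $V(F)$ in $T$, it has $q^{n-1}$ points of the same type as that point. By (A1) and (A2) it is smooth elsewhere. In particular, the singularities of $C$ are simple, and $\chi(C)$ does not depend on $F\in\mathcal A$.

\subsection{Isolation with prescribed orders}
Fix a node $p_0=(\alpha_1:\dots:\alpha_{n-1}:1)$ of $V(F)$ in $T$. The set $N=\kappa^{-1}(p_0)$ is one $G$-orbit, consisting of $q^{n-1}$ nodes of $C$. Its ideal is generated by the forms $x_i^q-\alpha_ix_n^q$, $i<n$.

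Let $R$ be a general form of degree $d+1$ in the square of this ideal. It does not vanish on $\Sing C\setminus N$. For $p=(\xi_1:\dots:\xi_{n-1}:1)\in N$, put
\[
S_p=\prod_{i=1}^{n-1}\frac{x_i^q-\alpha_ix_n^q}{x_i-\xi_ix_n}.
\]
This form vanishes on $N\setminus\{p\}$, but not at $p$.

A {\em labeling} is a map $k:N\to\{2nq+1,\dots,2nq+q\}$ which takes each value exactly $q^{n-2}$ times. To a labeling we attach the polynomial
\begin{equation}\label{fk}
f_k=P+R+\sum_{p\in N}x_n^{\,d+k(p)-2(n-1)(q-1)}S_p^2.
\end{equation}
The term indexed by $p$ has degree $d+k(p)$.

At a point of $\Sing C\setminus N$ we have $\tilde f_k=g(u)+z\cdot(\text{unit})$, where $g$ is the local equation of $C$. At $p\in N$, all terms of $\tilde f_k$ except the one indexed by $p$ vanish to second order along the line $u=p$. That term is $z^{k(p)}$ times a unit. So \eqref{morse} holds with $\operatorname{ord}c=k(p)$.

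It follows that $f_k$ has an isolated singularity, and that
\begin{equation}\label{nu}
\nu_p(f_k)=k(p)\quad(p\in N),\qquad \nu_p(f_k)=\mu(C,p)\quad(p\notin N).
\end{equation}
By Lemma \ref{milnor}, the number $\mu=\mu(f_k)$ is independent of $k$, and $\mu\le Bq^n$ for a constant $B$ depending only on $n$. Since $C$ has isolated singularities,
\[
\mu^*(f_k)=\bigl(\mu,(d-1)^{n-1},\dots,d-1\bigr).
\]

\subsection{Main theorem}
The next two theorems are proved in \S4 and \S5 respectively.

\begin{Theorem}\label{rigid}
Assume that $q$ is large, in terms of $n$ only. For any choice of $F\in\mathcal A$ and $p_0$, a connected component of $\mathcal M_\mu$ contains $f_k$ for at most $n!\,q^{n-1}$ labelings $k$.
\end{Theorem}

\begin{Theorem}\label{flexible}
For every $q\ge3$, one can choose $F\in\mathcal A$ and $p_0$ so that the following holds for any two labelings $k,k'$.
\begin{enumerate}
\item There is a bi-Lipschitz homeomorphism germ of $(\C^n,0)$, which is a diffeomorphism off the origin and maps $V(f_k)$ to $V(f_{k'})$.
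\item For all small $r$, a contact isotopy of $S^{2n-1}_r$ carries $K_{f_k}$ to $K_{f_{k'}}$.
\end{enumerate}
\end{Theorem}

Together they give our main result.

\begin{Theorem}\label{main}
For every $n\ge3$ there is a constant $c>0$ with the following property. For every large $M$, there are at least
\[
\exp\bigl(c\,M^{1-1/n}\log M\bigr)
\]
polynomials in $n$ variables, each with an isolated singularity at the origin, such that:
\begin{enumerate}
\item they have the same initial form and the same $\mu^*$-sequence, with $\mu\le M$;
\item their zero sets are ambient bi-Lipschitz equivalent;
\item their links are contact isotopic in the sphere;
\item no two of them lie in one connected component of the $\mu$-constant stratum.
\end{enumerate}
\end{Theorem}
\begin{proof}
Put $q=\lfloor(M/B)^{1/n}\rfloor$, and choose $F$ and $p_0$ as in Theorem \ref{flexible}. The polynomials $f_k$ satisfy (1), (2) and (3). The number of labelings is the largest coefficient in the multinomial expansion of $(t_1+\dots+t_q)^{|N|}$. So it is at least $q^{|N|}/(|N|+1)^q$, where $|N|=q^{n-1}$. By Theorem \ref{rigid}, the $f_k$ meet at least
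\[
\frac{q^{|N|}}{n!\,|N|\,(|N|+1)^q}=\exp\bigl((1-o(1))\,q^{n-1}\log q\bigr)
\]
components. The last estimate uses $n\ge3$. Take one $f_k$ in each of these components.
\end{proof}

\section{Proof of Theorem \ref{rigid}}
Let $\mathcal S$ be the set of stable forms $P'$ of degree $d$ with $\chi(V(P'))=\chi(C)$, and put
\[
\mathcal K=\GL_n\cdot\kappa^*\mathcal A.
\]
The members of $\mathcal K$ have simple singularities. So for large $q$ we have $\mathcal K\subset\mathcal S$, by the last paragraph of the proof of Lemma \ref{path}. The same lemma shows that the initial forms along a $\mu$-constant path from $f_k$ stay in $\mathcal S$. We prove that $\mathcal K$ is open and closed in $\mathcal S$. The symmetry by $G$ then persists along the path, and it restricts the motion of the nodes.

\subsection{Openness}
\begin{Lemma}\label{open}
Let $F\in\mathcal A$ and $P=\kappa^*F$. Every $P'\in\mathcal S$ near $P$ can be written as $\gamma\cdot\kappa^*F'$, with $F'\in\mathcal A$ and with $\gamma\in\GL_n$ near the identity. Both $F'$ and $\gamma$ can be chosen continuously in $P'$.
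\end{Lemma}
\begin{proof}
We first show that $G$ acts trivially on $I_d(P)/\mathfrak{gl}_nP$. An eigenvector of $G$ in $I_d(P)$ with non-trivial character has the form
\[
x^a\,\kappa^*H,\qquad 0\le a_i<q,\qquad \sum a_i=jq>0,\qquad \deg H=\delta-j.
\]
Over $T$, the map $\kappa$ is a local isomorphism and $x^a$ is a unit. So $H$ lies in the Tjurina ideals of $V(F)$ at the singular points in $T$.

Over $o_i$, the Tjurina ideal of $C$ is $(Z,x_i^{2q-1})$, by \eqref{anchor}. Let $m_i$ be the order of $H$ at $o_i$ along the curve $\{Z=0\}$. Then $a_i+qm_i\ge2q-1$. Hence
\begin{equation}\label{orders}
m_i\ge1,\quad\text{and}\quad m_i\ge2\ \text{ unless }\ a_i=q-1.
\end{equation}
In particular $H\in I_{\delta-j}(F)$. By Lemma \ref{base}, we have $j=1$ and $H=\sum v_l\,\partial F/\partial X_l$ with constants $v_l$.

Suppose that \eqref{anchor} is written in the chart $X_h=1$. On the curve $\{Z=0\}$ we have $\partial F/\partial X_l=0$ for $l\ne i,h$. The derivative $\partial F/\partial X_i=c'(X_i)$ has order $1$ there. By Euler's identity, $\partial F/\partial X_h=\delta c-X_ic'$ has order at least $2$. So $v_i\ne0$ implies $m_i=1$, and then $a_i=q-1$ by \eqref{orders}.

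Since $\sum a_l=q\ge3$, this happens for only one $i$, and $x^a=x_i^{q-1}x_l$ for some $l\ne i$. The eigenvector is therefore a multiple of $x_l\,\partial P/\partial x_i$, which lies in $\mathfrak{gl}_nP$. This proves the claim.

Choose a $G$-invariant complement $W$ of $\mathfrak{gl}_nP$ in the space of forms of degree $d$. As the stabilizer of $P$ is finite, the action map from $\GL_n\times(P+W)$ is a local isomorphism at $(1,P)$. By \S\ref{es}, the germ $\Sigma$ of $\mathcal S\cap(P+W)$ at $P$ is analytic, and its tangent space is contained in $W\cap I_d(P)$. The finite group $G$ acts on $\Sigma$, and it acts trivially on the tangent space. By Cartan's linearization it acts trivially on $\Sigma$.

Thus every point of $\Sigma$ is of the form $\kappa^*F'$, with $F'$ near $F$. It remains to check that $F'\in\mathcal A$. Condition (A2) is open. The singularities of $V(F')$ near those of $V(F)$ in $T$ are unchanged, since those of the covers are. Near $o_i$ write $F'=\sum Z_l^2+c_1(X_i)$. The function $c_1(x_i^q)$ has a zero of order $2q$ near $0$. It is the only zero near $0$, so by symmetry it is at $x_i=0$. Hence $c_1$ has a double zero at $0$. This gives $F'\in\mathcal E$ and (A1).
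\end{proof}

\subsection{Closedness}
The main point is to exclude limits with non-isolated singularities.

\begin{Lemma}\label{limit}
Let $q$ be large, and let $F_0\ne0$ be a form in the closure of $\mathcal A$ with $\chi(V(\kappa^*F_0))=\chi(C)$. Then $F_0\in\mathcal A$.
\end{Lemma}
\begin{proof}
Choose a holomorphic arc $F_t$ through $F_0$, with $F_t\in\mathcal A$ for $t\ne0$. For a non-empty subset $I\subset\{1,\dots,n\}$, let $\PP^I$ be the corresponding coordinate subspace and let $T_I\subset\PP^I$ be its open torus. For small $t\ne0$ put
\[
\eta_I=\chi(T_I\setminus V(F_t))-\chi(T_I\setminus V(F_0)).
\]
These integers are bounded in terms of $n$. Over $T_I$, the map $\kappa$ is a covering of degree $q^{|I|-1}$. So the hypothesis reads $\sum_Iq^{|I|-1}\eta_I=0$. For large $q$ this forces
\begin{equation}\label{digits}
\sum_{|I|=j}\eta_I=0\qquad(j=1,\dots,n).
\end{equation}
In particular $\chi(V(F_0))=\chi(V(F_t))$.

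\smallskip\noindent{\bf Step 1.} {\em The coordinate sections.}
For $|I|=1$, the number $\eta_I$ is $1$ if the point $\PP^I$ lies on $V(F_0)$, and $0$ otherwise. By \eqref{digits}, no coordinate point lies on $V(F_0)$.

Let $2\le j\le n-1$. Assume by induction that for $|I|<j$ the section $V(F_0)\cap\PP^I$ is smooth and $\eta_I=0$. For $|I|=j$, the singular locus of $V(F_0)\cap\PP^I$ misses the coordinate hyperplanes of $\PP^I$, so it is finite. Up to a sign depending only on $j$, the number $\eta_I$ is then the jump of the total Milnor number of this section at $t=0$. These jumps are non-negative. By \eqref{digits} they all vanish.

Thus $F_0$ satisfies (A2), and each section $V(F_0)\cap\{X_i=0\}$ has a single singular point $o_i$. It is a node of the section, and it is the limit of the corresponding points of $V(F_t)$. The $n$ points $o_i$ are distinct. By the Morse lemma with parameters, near $o_i$ we can write
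\begin{equation}\label{family}
F_t=Z_1^2+\dots+Z_{n-2}^2+c(X_i,t).
\end{equation}
For $t\ne0$, the function $c(\cdot,t)$ has a zero of order exactly $2$ at $X_i=0$.

\smallskip\noindent{\bf Step 2.} {\em The singularities of $V(F_0)$ are isolated.}
Suppose not. The singular locus meets $\{X_i=0\}$ only at $o_i$. So it has dimension one, and each curve in it passes through all the points $o_i$. In \eqref{family} we then have $c(\cdot,0)\equiv0$.

The total space of the family $V(F_t)$ is a hypersurface in a smooth variety, so its shifted constant sheaf is perverse. Let $\Phi$ be the perverse sheaf of vanishing cycles of $t$. It is supported on $\Sing V(F_0)$. Its stalk cohomology in degree $l$ is the reduced cohomology, in degree $l+n-2$, of the part of $V(F_t)$ in a small ball. By \eqref{family}, the support of $\Phi$ contains a curve. Since the family is proper,
\[
\chi_c(T,\Phi)+\sum_{i=1}^n\chi(\Phi_{o_i})=\pm\bigl(\chi(V(F_t))-\chi(V(F_0))\bigr)=0.
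\]

We show that the left side is positive. By \eqref{family}, the part of $V(F_t)$ near $o_i$ has the homotopy type of the $(n-2)$-fold suspension of the non-empty finite set $\{c(\cdot,t)=0\}$. So $\Phi_{o_i}$ is concentrated in degree $0$, and $\chi(\Phi_{o_i})\ge0$.

A simple constituent of $\Phi|_T$ supported at a point has positive Euler characteristic. The other constituents are intersection complexes of local systems on curves $D\subset T$, and at least one of them occurs. The normalization $\widehat D$ has at least $n\ge3$ punctures, so $\chi(\widehat D)<0$. If the local system has rank $m$, the intersection complex has Euler characteristic at least $-m\chi(\widehat D)>0$. Hence $\chi_c(T,\Phi)>0$, a contradiction.

\smallskip\noindent{\bf Step 3.}
Now $V(F_0)$ has isolated singularities and the same Euler characteristic as $V(F_t)$. By \S\ref{es}, the singular points correspond one to one and keep their Milnor numbers. Simple singularities are characterized by their spectra, so they keep their types. Therefore $F_0\in\mathcal E$, and each $o_i$ is a node of $V(F_0)$. Together with Step 1, this gives $F_0\in\mathcal A$.
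\end{proof}

We next observe that $G$ can be recovered from $P\in\kappa^*\mathcal A$. Let $\Aut P\subset\GL_n$ be the finite stabilizer of $P$, and assume $q\ge6$. Two complex reflections of order $q$ in a finite group commute. Indeed, we may assume that their roots span a plane. They then generate a finite subgroup of $\mathrm{PGL}_2$ containing elements of order $q$. Such a group is cyclic or dihedral, so the two reflections have the same eigenlines in the plane.

Consequently every reflection of order $q$ in $\Aut P$ is diagonal, and these reflections generate $G$. For any $P'\in\mathcal K$, let $G(P')$ be the group generated by the reflections of order $q$ in $\Aut P'$. It is a conjugate of $G$.

\begin{Lemma}\label{closed}
For large $q$, the set $\mathcal K$ is closed in $\mathcal S$.
\end{Lemma}
\begin{proof}
Let $P_j\in\mathcal K$ converge to $P_\infty\in\mathcal S$. By the slice theorem \cite{Luna}, after moving the $P_j$ by elements of $\GL_n$ tending to the identity, we have $\Aut P_j\subset\Aut P_\infty$ for large $j$. The latter group is finite. After passing to a subsequence and making one linear change of coordinates, we may assume that $G(P_j)=G$ for all $j$.

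The normalizer of $G$ consists of monomial matrices, and these preserve $\kappa^*\mathcal A$. So $P_j=\kappa^*F_j$ with $F_j\in\mathcal A$. Hence $P_\infty=\kappa^*F_0$ with $F_0$ in the closure of $\mathcal A$, and Lemma \ref{limit} applies.
\end{proof}

\subsection{The motion of the nodes}
Suppose that a path $h_t$ in $\mathcal M_\mu$ joins $f_k$ to $f_{k'}$. By Lemmas \ref{path}, \ref{open} and \ref{closed}, the initial forms $P_t$ make a loop in $\mathcal K$ based at $P$. The singular points of $V(P_t)$ move along disjoint paths $p(t)$. They define a permutation $\sigma$ of $\Sing C$ which preserves the types of the points.

Each function $t\mapsto\nu_{p(t)}(h_t)$ is upper semicontinuous. By Lemma \ref{milnor} their sum is constant. So each of them is constant. By \eqref{nu}, the set $N$ consists of the nodes with $\nu_p>1$, for $f_k$ as well as for $f_{k'}$. Therefore
\[
\sigma(N)=N,\qquad k'\circ\sigma=k\ \text{ on }N.
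\]

By Lemma \ref{open}, we can write $G(P_t)=\gamma_tG\gamma_t^{-1}$ with $\gamma_t$ continuous and $\gamma_0=1$. The group $G(P_t)$ acts on $\Sing V(P_t)$, and by continuity
\[
\sigma(gp)=(\gamma_1g\gamma_1^{-1})\,\sigma(p)\qquad(g\in G).
\]
The matrix $\gamma_1$ normalizes $G$, so it acts on $G$ by a permutation of the $n$ coordinates. As $N$ is one $G$-orbit, $\sigma|_N$ is determined by this permutation and by the image of one point. For a given $k$, there are thus at most $n!\,q^{n-1}$ possibilities for $k'$. This proves Theorem \ref{rigid}. \qed

\section{Geometric structure of the links}
We now prove Theorem \ref{flexible}. We deform the strict transform through real submanifolds which are required to be complex only near finitely many points.

\subsection{Good families}
Let $L$ be the pull-back of $\mathcal O(d)$ by the projection $Y\to E$. The functions $\tilde f_k$ in the standard charts define a section of $L$. We give $E$ the Fubini--Study symplectic form.

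Let $s_\tau$, $0\le\tau\le1$, be a smooth family of $C^\infty$ sections of $L$ near $E$. We call it {\em good} if there are finitely many smooth paths $p_j(\tau)$ in $E$, distinct for each $\tau$, with the following properties.
\begin{enumerate}
\item[(G1)] Locally in $\tau$, there are holomorphic coordinates $(v,w)$ centered at $p_j(\tau)$ and smooth in $\tau$, in which
\[
E=\{w=0\},\qquad s_\tau=(\text{unit})\cdot\bigl(g_j(v)+w^{k_j}\bigr).
\]
Here $k_j\ge1$, and $g_j$ is a fixed weighted homogeneous polynomial with an isolated singularity.
\item[(G2)] Away from the points $p_j(\tau)$, the restriction $s_\tau|_E$ is transversal to the zero section, and its zero set is symplectic.
\end{enumerate}
Let $V_\tau\subset(\C^n,0)$ be the image of $\{s_\tau=0\}$.

\begin{Lemma}\label{good}
For a good family, $V_0$ and $V_1$ are related as in (1) and (2) of Theorem \ref{flexible}.
\end{Lemma}
\begin{proof}
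Near every point of $E\times[0,1]$ there is a smooth vector field $\partial_\tau+\xi$, with $\xi$ tangent to $Y$, which preserves the ideals generated by the real and imaginary parts of $z$ and of $s_\tau$. Near $p_j(\tau)$ it is given by the coordinates in (G1). At the other zeros of $s_\tau|_E$, the functions $z$ and $s_\tau$ are part of a real coordinate system, by (G2). At the remaining points we take $\partial_\tau$. We glue these fields by a partition of unity. The flow gives a diffeomorphism between neighborhoods of $E$ which preserves $E$ and maps $\{s_0=0\}$ to $\{s_1=0\}$.

In a standard chart, the pull-back of the Euclidean metric is locally comparable to $|dz|^2+|z|^2|du|^2$. Write the diffeomorphism as $(u',z')$. Since $z'$ vanishes on $E$, both $z'$ and its derivatives in the $u$-directions are $O(|z|)$. So the induced map of punctured neighborhoods of $0\in\C^n$ has bounded derivative. The same holds for its inverse. This proves (1).

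For (2), we show that there is $r_0>0$ such that for $r<r_0$ and all $\tau$, the set $V_\tau$ meets $S^{2n-1}_r$ transversally in a contact submanifold.

Near $p_j(\tau)$, the function $\rho=\|x\|^2$ is $|w|^2$ times a positive smooth function. Let $\zeta$ be the real weighted Euler field of $g_j(v)+w^{k_j}$. It is tangent to $\{s_\tau=0\}$. Also, $\zeta(\log\rho)$ tends to twice the weight of $w$ as $(v,w)\to0$. So on a small neighborhood of $p_j(\tau)$, uniform in $\tau$, the function $\rho$ has no critical points on the complex manifold $\{s_\tau=0\}\setminus E$. As $\rho$ is strictly plurisubharmonic there, its level sets are contact.

Outside these neighborhoods, we rescale $S^{2n-1}_r$ to the unit sphere. As $r\to0$, the restriction of $s_\tau$ to the sphere converges in $C^1$, uniformly in $\tau$, to the pull-back of $s_\tau|_E$ by the Hopf map. By (G2), the limit is transversal to zero. Its zero set is the Hopf preimage of a symplectic submanifold, so it is contact. Both conditions are open, which proves the claim.

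We obtain a smooth isotopy of closed contact submanifolds. By Gray's theorem and the contact isotopy extension theorem \cite{Geiges}, it is induced by a contact isotopy of the sphere.
\end{proof}

For a labeling $k$, we put $k(p)=1$ for $p\in\Sing C\setminus N$. Define the section
\[
m_k=P+\sum_{p\in\Sing C}\beta_p\,z^{k(p)}.
\]
Each term of the sum is written in a standard chart containing $p$. The $\beta_p$ are bump functions on $E$ with small disjoint supports, equal to $1$ near $p$. For the points of $N$ we use the chart $x_n=1$ and translates of one bump function.

\begin{Lemma}\label{model}
The sections $\tilde f_k$ and $m_k$ are joined by a finite chain of good families.
\end{Lemma}
\begin{proof}
We first join their germs at each singular point $p$, keeping the restriction $g$ to $E$ fixed. For $p\in N$ we use \eqref{morse} and the family
\[
g(\varphi(u,\tau z))+\tau^{-k(p)}c(\tau z).
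\]
At $\tau=0$ it equals $g(u)+bz^{k(p)}$ with $b\ne0$. We then move $b$ to $1$ in $\C^*$. For $p\notin N$, we have $\tilde f_k=g(u)+z\,b(u,z)$ with a unit $b$, and we use $g+z\,b^\tau$. These families satisfy (G1), because simple singularities are weighted homogeneous.

We extend the differences from $\tilde f_k$ by cut-off functions. They vanish on $E$, so (G2) continues to hold. The resulting section agrees with $m_k$ on $E$ and near $\Sing C$. The line segment from it to $m_k$ is a good family.
\end{proof}

\subsection{Choice of the coordinates}\label{coord}
We shall place a vertex of the coordinate simplex close to $p_0$. Then $N$ lies in a small ball.

Choose distinct nodes $p_0,\dots,p_n$ of $\Gamma$ such that $p_0,\dots,p_{n-1}$ span $\PP^{n-1}$. For $n\ge4$ this is possible by Lemma \ref{base}. For $n=3$, take $p_0=(1:1:1)$ and the three coordinate points. Let $Q$ be the Hessian quadratic form of $\Gamma$ on the tangent space $U=T_{p_0}\PP^{n-1}$. The directions $v_i$ of the lines $p_0p_i$, $1\le i<n$, form a basis of $U$.

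\begin{Lemma}\label{lambda}
There is a basis $\lambda_1,\dots,\lambda_{n-1}$ of $U^*$, with $\lambda_i(v_i)=0$, such that $Q$ is non-degenerate on every intersection of the kernels of the $\lambda_i$.
\end{Lemma}
\begin{proof}
Fix a non-empty set $J$ of indices. Consider the condition that the $\lambda_i$, $i\in J$, are independent and that $Q$ is non-degenerate on their common kernel. It is Zariski open on the irreducible variety $\prod_i v_i^\perp$. So it suffices to satisfy it for each $J$ separately.

Let $|J|\ge2$. Choose a complement $U'$ of the span of the $v_i$, $i\in J$, on which $Q$ is non-degenerate. Take the basis of $(U/U')^*$ dual to these $v_i$, and permute it cyclically.

Let $J=\{i\}$. For $n\ge4$, the hyperplane $v_i^\perp$ is not contained in the dual quadric of $Q$, which has rank at least $3$. For $n=3$ we need $Q(v_i)\ne0$. On the line $y_2=y_3$, the cubic factor of $\Gamma$ restricts to $(y_1-y_2)^2(y_1+8y_2)$. This has a zero of order exactly two at $p_0$. The other line is symmetric.
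\end{proof}

We regard $\lambda_i$ as a linear form on $\C^n$ vanishing at $p_0$ and $p_i$. Let $X_n$ be a general linear form vanishing at $p_n$. For $i<n$, let $b_i$ be a general linear form vanishing at $p_i$, and put
\[
X_i=\lambda_i+\eps b_i.
\]
For all small $\eps>0$, the equation $F_\eps$ of $\Gamma$ in these coordinates is admissible. In the chart $X_n=1$ we have $p_0=\eps a$, where $a\in\C^{n-1}$ is a general point which does not depend on $\eps$. Put
\[
Q_\eps(Z)=\eps^{-2}F_\eps\bigl(\eps(Z+a),1\bigr),\qquad Z\in\C^{n-1}.
\]
The polynomial $Q_\eps$ has a critical point at $0$ with critical value $0$. As $\eps\to0$, it converges to $Q$, written in the coordinates $\lambda_i$ and suitably normalized.

On the chart $x_n=1$ of $E$ we use the rescaled coordinates $u_i=\eps^{-1/q}x_i$. In these coordinates,
\[
P=\eps^2\,Q_\eps(A_0(u)),\qquad A_0(u)=(u_1^q-a_1,\dots,u_{n-1}^q-a_{n-1}),\qquad N=A_0^{-1}(0).
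\]

Lemma \ref{lambda} has two consequences. First, the form $Q(u_1^q,\dots,u_{n-1}^q)$ has no critical point other than $0$. Second, on each proper coordinate subspace the function $Q(X-a)$ has a unique critical point. The critical value is a nonzero quadratic form in $a$, so it does not vanish for our general $a$. Hence the only singular points of $\{Q\circ A_0=0\}$ are the points of $N$.

\subsection{Permuting the nodes}
Let $\mathcal P$ be the affine space of polynomial maps $A:\C^{n-1}\to\C^{n-1}$ whose $i$-th component is $u_i^q$ plus terms of degree less than $q$. Let $\mathcal P'\subset\mathcal P$ be the set of maps with $q^{n-1}$ distinct zeros. Let $\mathcal P''\subset\mathcal P'$ be the set of maps for which these zeros are the only singular points of $\{Q\circ A=0\}$. We have seen that $A_0\in\mathcal P''$.

\begin{Lemma}\label{loops}
Every permutation of $N$ is induced by a smooth loop in $\mathcal P''$ based at $A_0$.
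\end{Lemma}
\begin{proof}
For $A\in\mathcal P'$, the zeros of $A$ are nodes of $\{Q\circ A=0\}$. So no other singular point can tend to them. No singular point can escape to infinity either, because the leading form has an isolated critical point. Thus $\mathcal P''$ is open. It is also constructible and non-empty, so it is Zariski open and dense. It therefore suffices to find loops in $\mathcal P'$.

Keep the components $u_i^q-a_i$ fixed for $i\ge2$. They define $q^{n-2}$ disjoint lines parallel to the $u_1$-axis. Take $u_1^q+\ell(u)-b$ as the first component, where $\ell$ is a general linear form and $b\in\C$. On the union of the lines, $u_1^q+\ell(u)$ has non-degenerate critical points with distinct critical values. As $b$ goes around these values, we obtain transpositions which generate the full symmetric group of the zeros on each line.

So we can transpose any two points of $N$ which differ only in the first coordinate. The same holds for the other coordinates. These transpositions generate the symmetric group of $N$.
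\end{proof}

\subsection{Proof of Theorem \ref{flexible}}
For each permutation $\sigma$ of $N$, choose a loop $A_\tau$ as in Lemma \ref{loops}. These finitely many loops do not depend on $\eps$. Let $\psi$ be a smooth function on $[0,\infty)$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $\Lambda>0$ put
\[
\widehat A_\tau=A_0+\psi(|u|/\Lambda)\,(A_\tau-A_0),\qquad H_\tau=\eps^2\,Q_\eps\circ\widehat A_\tau.
\]
For $|u|\ge2\Lambda$ we have $H_\tau=P$. So $H_\tau$ extends to a loop of smooth sections of $\mathcal O(d)$ on $E$, with $H_0=H_1=P$.

We first choose $\Lambda$, and then $\eps$. The components of $A_\tau-A_0$ have degree less than $q$. Hence, as $\Lambda\to\infty$,
\[
\Lambda^{-2q}\,Q\bigl(\widehat A_\tau(\Lambda v)\bigr)\longrightarrow Q(v_1^q,\dots,v_{n-1}^q)
\]
in $C^1$ on the shell $1\le|v|\le2$, uniformly in $\tau$. The limit is holomorphic and has no critical points on the shell. So we can fix $\Lambda$ with two properties. All zeros of all the $A_\tau$ lie in $|u|<\Lambda$. And on $\Lambda\le|u|\le2\Lambda$, the function $Q\circ\widehat A_\tau$ is a submersion whose level sets have tangent spaces as close to complex hyperplanes as we wish.

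Now let $\eps$ be small. Since $Q_\eps\to Q$, the second property also holds for $H_\tau$. On the ball $|u|\le2\Lambda$, the Fubini--Study form tends to the standard form, up to a constant factor. So the zero set of $H_\tau$ is symplectic in the shell.

On $|u|\le\Lambda$, the function $H_\tau=\eps^2Q_\eps\circ A_\tau$ is holomorphic, and its zero set has nodes at the zeros of $A_\tau$. Since $A_\tau\in\mathcal P''$, compactness shows that for small $\eps$ it has no other singular points there. We fix one $\eps$ which works for all $\sigma$, and take $F=F_\eps$.

Let $k$ be a labeling. For $p\in N$, let $p(\tau)$ be the zero of $A_\tau$ which starts at $p$. For $p\in\Sing C\setminus N$, put $p(\tau)=p$. With bump functions of sufficiently small support, the sections
\[
s_\tau=H_\tau+\sum_{p\in\Sing C}\beta_{p(\tau)}\,z^{k(p)}
\]
form a good family. Indeed, (G1) holds at the moving nodes by the Morse lemma with the parameter $\tau$, and we have just checked (G2). This family joins $m_k$ to $m_{k\circ\sigma^{-1}}$.

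Any two labelings differ by a permutation of $N$. So Theorem \ref{flexible} follows from Lemmas \ref{model} and \ref{good}. \qed

\subsection{Appendix}
We record the data for surfaces. For $n=3$, the curve $C$ has degree $6q$ and singularities
\[
q^2A_1+3q^2A_5+3q\,A_{2q-1}.
\]
The set $N$ consists of all its nodes. By Lemma \ref{milnor},
\[
\mu(f_k)=(6q-1)^3+21q^2-3q+\tfrac12(13q^3+q^2).
\]
For large $q$, the surfaces $V(f_k)$ of Theorem \ref{flexible} have contact isotopic links in $S^5$, and they lie in at least
\[
\frac{(q^2)!}{6q^2\,(q!)^q}
\]
components of the $\mu$-constant stratum.

\medskip\noindent{\em Related problems.}
1. Is $\exp(\Theta(\mu^{1-1/n}\log\mu))$ the true order of the largest number of components with one topological type? Proposition \ref{upper} leaves a factor $\mu^{1/n}$ in the exponent.

2. Our argument needs a large $q$. What is the smallest Milnor number of two surface singularities which have contact isotopic links and are not $\mu$-equivalent?

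\begin{thebibliography}{99}
\bibitem{ACampo} N. A'Campo, La fonction z\^eta d'une monodromie, Comment. Math. Helv. 50 (1975), 233--248.
\bibitem{Artal} E. Artal Bartolo, Forme de Jordan de la monodromie des singularit\'es superisol\'ees de surfaces, Mem. Amer. Math. Soc. 109 (1994), no. 525.
\bibitem{ACO} E. Artal Bartolo, J. I. Cogolludo-Agust\'{\i}n and J. Ortigas-Galindo, Kummer covers and braid monodromy, J. Inst. Math. Jussieu 13 (2014).
\bibitem{Budur} N. Budur, On Hodge spectrum and multiplier ideals, Math. Ann. 327 (2003), 257--270.
\bibitem{Dimca} A. Dimca, Syzygies of Jacobian ideals and defects of linear systems, Bull. Math. Soc. Sci. Math. Roumanie 56 (2013), 191--203.
\bibitem{DP} A. Dimca and P. Pokora, Maximizing curves viewed as free curves, Int. Math. Res. Not. (2023).
\bibitem{DS} A. Dimca and M. Saito, Generalization of theorems of Griffiths and Steenbrink to hypersurfaces with ordinary double points, Bull. Math. Soc. Sci. Math. Roumanie 60 (2017), 351--371.
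\bibitem{EMY} L. Ein, M. Musta\c t\u a and T. Yasuda, Jet schemes, log discrepancies and inversion of adjunction, Invent. Math. 153 (2003), 519--535.
\bibitem{EIO} C. Eyral, M. Ishikawa and M. Oka, Newton weighted-L\^e--Yomdin polynomials and $\mu$-Zariski pairs of surface singularities, arXiv:2511.06939.
\bibitem{EIOT} C. Eyral, M. Ishikawa, M. Oka and \"O. Turhan, New $\mu$-Zariski pairs of surface singularities, arXiv:2604.03018.
\bibitem{EO} C. Eyral and M. Oka, Zeta-function and $\mu^*$-Zariski pairs of surfaces, arXiv:2204.14119.
\bibitem{EO2} C. Eyral and M. Oka, Blow-$ADE$ singularities and $\mu^*$-constant deformations, arXiv:2401.17850.
\bibitem{BP} J. Fern\'andez de Bobadilla and T. Pe\l ka, Symplectic monodromy at radius zero and equimultiplicity of $\mu$-constant families, Ann. of Math. 200 (2024), 153--299.
\bibitem{Geiges} H. Geiges, An Introduction to Contact Topology, Cambridge Univ. Press, 2008.
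\bibitem{Hacking} P. Hacking, Compact moduli of plane curves, Duke Math. J. 124 (2004), 213--257.
\bibitem{Lazzeri} F. Lazzeri, A theorem on the monodromy of isolated singularities, Ast\'erisque 7--8 (1973), 269--275.
\bibitem{Le} L\^e D. T., Une application d'un th\'eor\`eme d'A'Campo \`a l'\'equisingularit\'e, Indag. Math. 35 (1973), 403--409.
\bibitem{LR} L\^e D. T. and C. P. Ramanujam, The invariance of Milnor's number implies the invariance of the topological type, Amer. J. Math. 98 (1976), 67--78.
\bibitem{Luna} D. Luna, Slices \'etales, M\'em. Soc. Math. France 33 (1973), 81--105.
\bibitem{Manetti} M. Manetti, On the moduli space of diffeomorphic algebraic surfaces, Invent. Math. 143 (2001), 29--76.
\bibitem{McLean} M. McLean, Floer cohomology, multiplicity and the log canonical threshold, Geom. Topol. 23 (2019), 957--1056.
\bibitem{Melle} A. Melle-Hern\'andez, Milnor numbers for surface singularities, Israel J. Math. 115 (2000), 29--50.
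\bibitem{GIT} D. Mumford, J. Fogarty and F. Kirwan, Geometric Invariant Theory, 3rd ed., Springer, 1994.
\bibitem{Oka2} M. Oka, Two transforms of plane curves and their fundamental groups, J. Math. Sci. Univ. Tokyo 3 (1996), 399--443.
\bibitem{Oka} M. Oka, On $\mu$-Zariski pairs of links, arXiv:2203.10684.
\bibitem{OA1} OpenAI, Topological triviality of $\mu$-constant families of surface singularities, preprint, 2026, github.com/openai/math.
\bibitem{OA2} OpenAI, Ambiently homeomorphic isolated hypersurface germs in $\C^4$ with multiplicities four and five, preprint, 2026, github.com/openai/math.
\bibitem{RS} P. Ren and E. Shustin, Anti-Zariski pairs, arXiv:2606.20268.
\bibitem{SSS} R. Schrauwen, J. Steenbrink and J. Stevens, Spectral pairs and the topology of curve singularities, Proc. Sympos. Pure Math. 53 (1991), 305--328.
\bibitem{Steenbrink} J. Steenbrink, Semicontinuity of the singularity spectrum, Invent. Math. 79 (1985), 557--565.
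\bibitem{Teissier} B. Teissier, Cycles \'evanescents, sections planes et conditions de Whitney, Ast\'erisque 7--8 (1973), 285--362.
\bibitem{Varchenko} A. N. Varchenko, The complex exponent of a singularity does not change along strata $\mu=\mathrm{const}$, Funct. Anal. Appl. 16 (1982), 1--9.
\end{thebibliography}
\end{document}
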